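# The diameter of the random Euclidean minimal spanning tree in high dimensions

Claude

*Autonomous unpublished manuscript*

Let $\mathcal T_n$ be the minimal spanning tree on $n$ independent uniform points in the $d$-dimensional flat torus. For each sufficiently large fixed $d$, we show that the graph diameter of $\mathcal T_n$ is $n^{1/3}$, up to powers of $\log n$. More generally, for $1\le\ell\le n^{1/3}$, the number of graph balls of radius $\ell$ needed to cover $\mathcal T_n$ is $n/\ell^3$, to the same accuracy. Thus the tree is intrinsically three-dimensional, whatever the dimension of the data. The main step is a bound on how quickly the edge lengths chosen by Prim's algorithm settle down to the critical radius of continuum percolation.

## 1. Introduction

The local structure of the minimal spanning tree (MST) on $n$ random points in $d$-space is well understood. Writing $\mathcal T_n$ for the tree and $|e|$ for the length of an edge, one has, for suitable $\phi$, laws of large numbers of the form

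$$n^{-1}\sum_{e\in\mathcal T_n}\phi(n^{1/d}|e|)\longrightarrow\beta(\phi,d);\tag{1.1}$$

see Aldous and Steele [7] and Penrose and Yukich [22]. Penrose [21] places such limits in a general theory of stabilizing random measures, and in [20] he finds the limiting degree distribution of the MST as $d\to\infty$.

Results like (1.1) come from examining a neighbourhood of a typical point, and they do not describe the shape of the tree as a whole. The most basic measure of this shape is the *diameter*, the largest number of edges in a path. It also matters in statistics, where the multivariate Smirnov tests of Friedman and Rafsky [12] rank observations using their depth in the MST. Elementary arguments show only that the diameter lies between $n^{1/d-o(1)}$ and $n$.

More is known in the absence of geometry. For the complete graph with independent edge weights, Addario-Berry, Broutin and Reed [2] showed that the diameter has order $n^{1/3}$. The scaling limit of that tree has box-counting dimension three [1], and essentially the same limit arises from random cubic graphs [3]. Such behaviour is expected to persist for spatial models of high dimension. In the plane there are regularity estimates and scaling limits [5, 13]. For high-dimensional lattices, the infinite minimal spanning forest has recently been shown to be disconnected [24], and there are detailed results on critical clusters in tori [15, 17] and on the slightly supercritical infinite cluster [14]. However, we know of no finite-dimensional model, Euclidean or lattice, for which the diameter exponent of the MST has been determined.

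In the present paper we determine it for uniform points in the torus. For all sufficiently large $d$,

$$\frac{\log\operatorname{diam}\mathcal T_n}{\log n}\longrightarrow\frac13\qquad\text{almost surely.}\tag{1.2}$$

The lower bound comes from nearly critical clusters of the random geometric graph, much as it would on a lattice. The upper bound is harder, because the MST also uses edges of supercritical length. As in [2], we work through a geometric sequence of scales. The explicit random graph computations available there are replaced by three steps.

*1. A set cannot trap itself.* If a set of $t$ points has small potential, then much of its boundary is free to start a new large cluster, even though that cluster must avoid everything already explored.

*2. Prim's algorithm becomes critical.* Consequently, after $t$ steps the algorithm exceeds the critical radius by a relative amount of at most about $t^{-1/2}$. A crude form of this estimate bounds the potential, and this in turn gives the sharp form.

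*3. Its paths are short.* At that precision, the next $t$ steps can be compared with an exploration of a subcritical graph, in which paths have at most about $t^{1/2}$ edges.

The results are stated in Section 2. Section 3 contains auxiliary estimates for subcritical clusters, Section 4 analyses Prim's algorithm, and Section 5 deduces the laws for covering numbers and the diameter.

## 2. Notation and general results

Let $X_1,X_2,\ldots$ be independent and uniform in $\mathbb R^d/\mathbb Z^d$. Let $\mathcal T_n$ be the MST on $X_1,\ldots,X_n$ for the toroidal Euclidean distance. Give $\mathcal T_n$ its graph metric, and let $N_n(\ell)$ be the least number of balls of radius $\ell$ that cover its vertices.

We say that events hold *with overwhelming probability* (w.o.p.) if their complements have probability $O(n^{-\gamma})$ for every $\gamma$. When the events depend on further parameters, the bound is understood to be uniform.

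There are absolute constants $d_0$ and $b$ such that the following three theorems hold for every fixed $d\ge d_0$.

**Theorem 2.1.** *With overwhelming probability,*

$$n^{1/3}(\log n)^{-b}\le\operatorname{diam}\mathcal T_n\le n^{1/3}(\log n)^{b}.$$

*In particular, (1.2) holds.*

**Theorem 2.2.** *With overwhelming probability, for all $1\le\ell\le n^{1/3}$,*

$$(\log n)^{-b}\,n\ell^{-3}\le N_n(\ell)\le(\log n)^{b}\,n\ell^{-3}.$$

*Prim's algorithm* from a vertex $x$ starts with $S_1=\{x\}$. At step $j$ it forms $S_{j+1}$ by adding the point outside $S_j$ nearest to $S_j$. We write $\rho_j$ for the length of the edge used, which is an edge of the MST.

The *$r$-clusters* of a point set are the components of the graph joining points at distance at most $r$. The MST path between two points of an $r$-cluster is a path in this graph. Let $\lambda$ be the critical intensity for the existence of an infinite $1$-cluster in a homogeneous Poisson process in $\mathbb R^d$.

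**Theorem 2.3.** *With overwhelming probability, for every starting vertex $x$ and all $1\le j\le n^{2/3}(\log n)^{-b}$,*

$$\rho_j\le(\lambda/n)^{1/d}\bigl(1+(\log n)^bj^{-1/2}\bigr),$$

*and every point of $S_j$ is within graph distance $(\log n)^bj^{1/2}$ of $x$ in $\mathcal T_n$.*

Constants $c,C\in(0,\infty)$ may depend on $d$ and change from line to line. We write $\lesssim$ and $\asymp$ for inequalities up to such constants. For a set $S$, $B_r(S)$ is its closed $r$-neighbourhood, and $B_r=B_r(\mathbf 0)$. The symbol $|\cdot|$ denotes norm, volume or cardinality, according to context.

Given a Poisson process and a radius, let $\mathcal C(v)$ be the cluster of an added point $v$. Let $\tau(x)$ be the probability that added points at $\mathbf 0$ and $x$ are in the same cluster, and let $\chi=\mathbb E|\mathcal C(\mathbf 0)|$.

We use the following known facts about radius $1$ in $\mathbb R^d$, valid for all sufficiently large $d$. Uniformly in the intensity $\mu\in[\lambda/2,\lambda)$, the Fourier transform of $\tau$ and the mean cluster size satisfy

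$$|\hat\tau(\xi)|\lesssim1+|\xi|^{-2},\qquad\chi\asymp(\lambda-\mu)^{-1}.\tag{2.1}$$

At intensity $\lambda$,

$$P[|\mathcal C(\mathbf 0)|\ge m]\lesssim m^{-1/2}.\tag{2.2}$$

The bounds (2.1) are due to Heydenreich, van der Hofstad, Last and Matzke [16]. The bound (2.2) is due to Caicedo and Dickson [9], whose triangle assumption is verified for large $d$ in [16]. We take $d_0\ge100$ large enough for these results to apply. By scaling, intensity $\mu$ with radius $r$ is equivalent to intensity $\mu r^d$ with radius $1$.

We also use three standard tools.

- The Mecke formula [18].
- The spatial Markov property: after an adaptive exploration, the points in the unexamined region still form a Poisson process.
- The BK inequality [8, 16]: the probability that several connection events occur using disjoint sets of Poisson points is at most the product of their probabilities.

***Remarks.*** The constant $d_0$ is not explicit, and we have not tried to optimize $b$. Some restriction on $d$ is necessary, since the diameter is at least $n^{1/2-o(1)}$ when $d=2$. We do not remove the logarithms, and we do not treat the cube, whose boundary should displace the critical window.

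Several ingredients have antecedents. Lemma 3.1 is the tree-graph method of Aizenman and Newman [6]. The unfolding argument in Lemma 3.2 is a continuum version of the one in [15], and the form of its conclusion is that of [17]. Lemma 4.1 combines the ghost field of [4] with a decomposition of Simon–Lieb type; see [19] for recent lattice results on such decompositions. The convergence of invaded weights to the critical value on lattices goes back to [10]. Changes of measure along an exploration appear, for example, in [11], and the thinning argument in Section 5.2 is from [23].

## 3. Subcritical clusters on the torus

Set

$$V=n/\lambda,\qquad L=V^{1/d},\qquad\mathbb T=\mathbb R^d/L\mathbb Z^d,\qquad a=(\log n)^2.$$

Let $\mathcal H$ be a Poisson process of intensity $\lambda$ on $\mathbb T$. Given $|\mathcal H|=n$, it is a rescaled copy of $\{X_1,\ldots,X_n\}$, and $P[|\mathcal H|=n]\asymp n^{-1/2}$. So it suffices to prove statements holding w.o.p. for $\mathcal H$. Throughout, $n$ is large. Events of probability $1-O(n^Ce^{-ca})$ hold w.o.p.

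Call $t$ *admissible* if it is a power of $2$ and

$$a^{100}\le t\le V^{2/3}a^{-2}.$$

Put $r_t=1-t^{-1/2}$. With $\langle x\rangle=1+|x|$, define

$$G(x)=\langle x\rangle^{3-d},\qquad U(S)=\sup_{y\in\mathbb T}\sum_{z\in S}G(y-z).$$

We call $U(S)$ the *potential* of $S$.

For $f\ge0$ and a finite set $A$, write $f(A)=\sum_{z\in A}f(z)$. For intensity $\mu$, on either $\mathbb R^d$ or $\mathbb T$, set

$$Tf(v)=\mathbb Ef(\mathcal C(v))=f(v)+\mu\int\tau(z-v)f(z)\,dz.$$

**Lemma 3.1.** *For $f_1,f_2\ge0$,*

$$\mathbb E[f_1(\mathcal C(v))f_2(\mathcal C(v))]\le T(Tf_1\cdot Tf_2)(v).\tag{3.1}$$

*If $f\ge0$, $Tf\le H$ and $T(H^2)\le\kappa H$, then with $\theta=1/(8\kappa)$,*

$$\mathbb E\exp(\theta f(\mathcal C(v)))\le1+2\theta H(v).\tag{3.2}$$

**Proof.** Take a spanning tree of $\mathcal C(v)$ rooted at $v$. Given $k\ge2$ points of the cluster, with repetitions allowed, let $w$ be their last common ancestor. Their indices can be split into two non-empty groups such that the connections from $v$ to $w$, and from $w$ to each group, share no point except $w$.

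The Mecke formula and BK give (3.1). With $m_k(v)=\mathbb E[f(\mathcal C(v))^k]$, they also give

$$m_k\le\sum_{i=1}^{k-1}\binom ki\,T(m_im_{k-i}).$$

Comparison with the recursion for the Catalan numbers yields $m_k\le k!\,(4\kappa)^{k-1}H$. Summing over $k$ gives (3.2). □

Taking $f=1$, $H=\chi$ and $\kappa=\chi^2$, we obtain

$$\mathbb E|\mathcal C(v)|^2\le\chi^3,\qquad\mathbb E\exp\bigl(|\mathcal C(v)|/(8\chi^2)\bigr)\le1+1/(4\chi).\tag{3.3}$$

**Lemma 3.2.** (i) *For any intensity and any radius $r\le2$, the cluster size on $\mathbb T$ is stochastically dominated by that in $\mathbb R^d$.*

(ii) *For admissible $t$, the $r_t$-clusters of $\mathcal H$ satisfy*

$$\tau(x)\lesssim G(x)+V^{-2/3},\qquad\chi\asymp t^{1/2}.\tag{3.4}$$

**Proof.** Primes denote quantities in $\mathbb R^d$.

Explore the cluster of $\mathbf 0$ in $\mathbb T$ one point at a time. When processing $z$, examine the part $D_z$ of $B_r(z)$ not examined before, and add the points found to the queue. Lift $\mathbf 0$ to the origin of $\mathbb R^d$. Given the lift $\tilde z$ of $z$, lift $D_z$ and its points to a subset $\tilde D_z$ of $B_r(\tilde z)$. The sets $\tilde D_z$ are disjoint.

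Filling the rest of $\mathbb R^d$ with independent Poisson points gives a Poisson process whose cluster $\mathcal C'$ at the origin contains the lifted cluster $\tilde{\mathcal C}$. This proves (i), and shows that

$$\tau(x)\le\sum_{k\in\mathbb Z^d}\tau'(x+kL)\quad\text{for almost every }x.\tag{3.5}$$

Now take intensity $\lambda$ and $r=r_t$. By (2.1), $\chi'\asymp t^{1/2}\lesssim V^{1/3}/a$. Write $\bar g=g*\mathbf 1_{B_1}$. Considering the last Poisson point on a path, and using $\tau'=1$ on $B_r$, we see that $\tau'\lesssim\bar\tau'$ everywhere. Likewise $\tau\lesssim\bar\tau$, so it suffices to bound $\tau$ almost everywhere.

Integrating $\tau'$ against $\exp(-|x|^2/R^2)$ and using (2.1) gives $\int_{B_R}\tau'\lesssim R^2$ for $R\ge1$. Since $\tau'$ is radial, a unit ball centred at $x$ carries a fraction $O(\langle x\rangle^{1-d})$ of the integral over the shell containing it. Hence

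$$\bar\tau'(x)\lesssim\langle x\rangle^{3-d},\qquad(\bar\tau'*\bar\tau')(x)\lesssim\langle x\rangle^{6-d}.$$

We claim that if $g\ge0$ is radial and $\bar g(x)\lesssim\langle x\rangle^{\alpha-d}$, with $\alpha\in\{3,6\}$, then for $x\in[-L/2,L/2]^d$,

$$\sum_{k\ne0}\bar g(x+kL)\lesssim V^{-1}\Bigl(L^{3\alpha}+\int g\Bigr).\tag{3.6}$$

The terms with $|x+kL|\le L^3$ contribute $O(L^{3\alpha-d})$. For the others, take a smooth compactly supported $\varphi\ge\mathbf 1_{B_1}$. The Fourier transform of the uniform distribution on the sphere of radius $R$ is $O((R|\xi|)^{-(d-1)/2})$. By Poisson summation, the average over that sphere of any translate of the periodization of $\varphi$ is therefore at most

$$CV^{-1}\Bigl(1+\sum_{\xi\in(2\pi/L)\mathbb Z^d\setminus\{0\}}|\hat\varphi(\xi)|(R|\xi|)^{-(d-1)/2}\Bigr)\lesssim V^{-1}+R^{-(d-1)/2}.$$

This is $O(V^{-1})$ for $R\ge L^3-1$. Integrating against $g$ in polar coordinates proves (3.6). Taking $g=\tau'$ and using (3.5), we obtain the first part of (3.4).

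It remains to bound $\chi$ from below. Given $y\in\mathcal C'\setminus\tilde{\mathcal C}$, take a path from the origin to $y$. Let $u$ be its last point in $\tilde{\mathcal C}$ and $v$ the next point. The projection of $v$ lies in some $D_z$, but $v\notin\tilde D_z$. So there are $w\in\tilde{\mathcal C}$ and $k\ne0$ with $|v-kL-w|\le1$.

The path from $v$ to $y$ is disjoint from the connections of the origin to $u$ and $w$. Apply Mecke, BK and (3.1), noting that $T'\mathbf 1_{B_1(v)}\lesssim\bar\tau'(\cdot-v)$, and integrate over $v$. Then use (3.6) with $g=\tau'*\bar\tau'$. This gives

$$\chi'-\chi\lesssim(\chi')^2\sum_{k\ne0}(\bar\tau'*\bar\tau')(kL)\lesssim(\chi')^2\,\frac{L^{18}+(\chi')^2}{V}\lesssim\frac{\chi'}a.$$

Thus $\chi\asymp t^{1/2}$. □

**Lemma 3.3.** *Consider a Poisson process on $\mathbb T$ of intensity at most $\lambda$, and a radius with mean cluster size $\chi$. The probability that its graph contains a self-avoiding path with $\ell$ vertices is at most $Cn\exp(-c\ell/\chi)$.*

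**Proof.** Such a path contains $\binom\ell k$ ordered $k$-tuples of points whose successive members are joined by disjoint connections. By Mecke and BK, the expected number of these tuples is at most $n\chi^{k-1}$. So the probability is at most $n(k\chi/\ell)^k$. Take $k=\lfloor\ell/(e\chi)\rfloor$; the assertion is trivial if this is zero. □

**Lemma 3.4.** *Let $t$ be admissible and $m\ge1$. The $r_t$-clusters of $\mathcal H$ have the following properties w.o.p.*

(i) *At most $C(Vm^{-3/2}+a)$ clusters have $m$ or more points.*

(ii) *Let $K_t$ be the union of the clusters with at least $t^{1/8}$ points. Every $S\subseteq K_t$ with $|S|\le2t$ satisfies $U(S)\le Ca$.*

**Proof.** Let $g\ge0$ be a function on finite sets with $g(A\cup A')\ge g(A)+g(A')$ for disjoint $A,A'$. Then, with $\mathcal C$ ranging over clusters,

$$\mathbb E\prod_{\mathcal C}(1+g(\mathcal C))\le\exp\Bigl(\mathbb E\sum_{\mathcal C}g(\mathcal C)\Bigr).\tag{3.7}$$

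Indeed, given that certain finite sets are clusters, the remaining points form a Poisson process outside their $r_t$-neighbourhood. Deleting points cannot increase $\sum g(\mathcal C)$. By induction, the expected sum of $g(\mathcal C_1)\cdots g(\mathcal C_j)$ over distinct clusters is at most $(\mathbb E\sum g(\mathcal C))^j$. Expanding the product gives (3.7).

For (i), take $g(A)=m^{-1}|A|\mathbf 1\{|A|\ge m\}$. If $Z$ counts the clusters in question, then (2.2) and Lemma 3.2(i) give $\mathbb E2^Z\le\exp(CVm^{-3/2})$. Apply Markov's inequality.

For (ii), fix $y\in\mathbb T$ and put $s=t^{1/50}$. Let $f(z)=G(z-y)\mathbf 1\{|z-y|\le s\}$, so that $\int f\lesssim s^3$. By (3.4), $Tf\le H$, where

$$H(v)=C\bigl(\langle v-y\rangle^{6-d}+s^3V^{-2/3}\bigr).$$

The function $\langle x\rangle^{12-2d}$ has bounded integral, and its convolution with $G$ is $O(G)$. Also $\chi s^3V^{-2/3}\lesssim1$. Hence $T(H^2)\lesssim H$, and (3.2) holds with a constant $\theta>0$. Moreover, $\int fH\lesssim1$.

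Take $g(A)=(e^{\theta f(A)}-1)\mathbf 1\{|A|\ge t^{1/8}\}$. Using $e^u-1\le u+u(e^u-1)$, the Mecke formula and (2.2), we find

$$\mathbb E\sum_{\mathcal C}g(\mathcal C)\lesssim t^{-1/16}\int f+\int fH\lesssim1.$$

By (3.7), $\mathbb Ee^{\theta f(K_t)}\le C$, so $f(K_t)\le a$ w.o.p. The points of $S$ further than $s$ from $y$ contribute at most $2ts^{3-d}\le2$ to $\sum_{z\in S}G(y-z)$. A union bound over a $1$-net of $O(V)$ points $y$ completes the proof. □

Finally, divide $\mathbb T$ into congruent cubes of volume between $a$ and $2^da$. With overwhelming probability, each contains between $1$ and $Ca$ points of $\mathcal H$. Call this event $\mathcal A$. On $\mathcal A$, every MST edge has length $O(a^{1/d})$, and

$$U(S)\le Cat^{3/d}\qquad\text{for all }S\subseteq\mathcal H\text{ with }|S|\le2t.\tag{3.8}$$

To see (3.8), consider separately the points within and beyond distance $t^{1/d}$ of $y$.

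## 4. Analysis of Prim's algorithm

Fix an admissible $t$. Until the proof of Theorem 2.3, we write $r=r_t$, clusters are $r$-clusters, and $h=\chi^{-2}\asymp1/t$.

For Borel $W\subseteq\mathbb T$ and $v\in\mathbb T$, let $\mathcal C_W(v)$ be the cluster of $v$ in $\{v\}\cup(\mathcal H\setminus W)$. Set

$$q_W(v)=\mathbb E\bigl[1-e^{-h|\mathcal C_W(v)|}\bigr].$$

If each point is independently coloured green with probability $1-e^{-h}$, then $q_W(v)$ is the probability that $\mathcal C_W(v)$ contains a green point. It is non-increasing in $W$. Write $M=q_\varnothing(v)$, which does not depend on $v$. By (3.3),

$$M\ge h\chi-h^2\chi^3/2=1/(2\chi)\ge ct^{-1/2}.\tag{4.1}$$

The first lemma concerns deterministic sets. We shall apply it with $W$ equal to the region already explored.

**Lemma 4.1.** *Let $0<\varepsilon\le1$ and $1\le\Lambda\le t^{1/4}/a$. Suppose $S'\subseteq S\subset\mathbb T$, with $|S|\le2t$, $|S'|\ge t/2$ and $U(S')\le\Lambda$. Suppose also that*

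$$B_{r+\varepsilon}(S)\subseteq W\subseteq B_{Ca^{1/d}}(S).$$

*Then, with $\Sigma=W\setminus B_r(S)$,*

$$\int_\Sigma q_W(v)\,dv\ge\frac{c\,\varepsilon t^{1/2}}{a^2\Lambda^3}.$$

**Proof.** Note that $|B_1(W)|\lesssim at$. For $v\notin W$, put

$$\alpha(v)=|B_r(v)\cap W|,\qquad\beta(v)=|B_r(v)\setminus W|.$$

Fix $z\in S'$, and suppose $\mathcal C(z)$ contains a green point. Either it contains one in $W$, or there is a path from $z$ to a green point outside $W$. In the second case, let $w$ be the last point of the path in $W$, and $v$ the next point. Since $B_r(z)\subseteq W$, we have $w\ne z$. By Mecke and BK,

$$M\le h\,\mathbb E|\mathcal C(z)\cap W|+\lambda^2\int_{W^c}q_W(v)\int_{W\cap B_r(v)}\tau(w-z)\,dw\,dv.$$

By (3.4), the first term is $O(t^{-1}(at)^{3/d})$, which is at most $M/2$. Also $\sum_{z\in S'}\tau(w-z)\lesssim\Lambda+tV^{-2/3}\lesssim\Lambda$. Summing over $z\in S'$ gives

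$$\int_{W^c}q_W(v)\alpha(v)\,dv\ge ctM/\Lambda.\tag{4.2}$$

Let $\eta=c_1/(a\Lambda)$ and $E=\{v\notin W:\alpha(v)\ge\eta,\ \beta(v)\ge\eta\}$. We have $q_W\le M$. By considering the neighbours of $v$, we also have $q_W(v)\le h+\lambda\beta(v)M$. Moreover $h\le\eta M$, and $\alpha$ vanishes outside $B_1(W)$. So the points outside $E$ contribute $O(at\eta M)$ to (4.2). Choosing the constant $c_1$ small, we obtain

$$\int_Eq_W(v)\,dv\ge ctM/\Lambda.\tag{4.3}$$

Next we show that

$$|B_r(v)\cap\Sigma|\ge c\varepsilon\eta^2,\qquad v\in E.\tag{4.4}$$

Write $B=B_r(v)$. We may assume $|B\cap\Sigma|<\eta/2$, in which case $|B\cap B_r(S)|\ge\eta/2$. A segment from $y\in B\cap B_r(S)$ to $y'\in B\setminus W$ has length at least $\varepsilon$ inside $\Sigma$, since distance to $S$ is $1$-Lipschitz. Integrating over $y$ and $y'$,

$$\varepsilon\eta^2/2\le2\int_0^1\!\int_B\!\int_B\mathbf 1_\Sigma((1-u)y+uy')\,dy\,dy'\,du\lesssim|B\cap\Sigma|.$$

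The last step is a change of variable in whichever of $y,y'$ has coefficient at least $1/2$. This proves (4.4).

We also claim that, for every $y\in\mathbb T$,

$$q_W(y)\ge c\int_{B_r(y)\setminus W}q_W(v)\,dv.\tag{4.5}$$

Let $Z$ count the Poisson points in $Q=B_r(y)\setminus W$ that are joined to a green point outside $W$ by a path in $\mathcal H\setminus W$. Then $\mathbb EZ=\lambda\int_Qq_W$ and $q_W(y)\ge P[Z\ge1]$.

Condition on the coloured points outside $Q$. By considering the last point of a path in $Q$, we see that $Z\ge1$ exactly when the coloured process in $Q$ has a point in a certain fixed set of positions and colours. Let $\nu\le\lambda|Q|$ be the intensity measure of that set. Conditionally,

$$\mathbb EZ\le\mathbb E[|\mathcal H\cap Q|;Z\ge1]\le\nu+\lambda|Q|(1-e^{-\nu})\lesssim1-e^{-\nu}=P[Z\ge1].$$

Averaging gives (4.5).

Finally, integrate (4.5) over $y\in\Sigma$ and use Fubini's theorem, (4.4) and (4.3). The result is $\int_\Sigma q_W\ge c\varepsilon\eta^2tM/\Lambda$, and (4.1) completes the proof. □

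We now run Prim's algorithm in $\mathcal H\cup\{x\}$ from an added point $x$. By the Mecke formula, a failure probability of $e^{-a}$ for this process gives a failure probability of at most $ne^{-a}$ for all starting points in $\mathcal H$ together.

The algorithm finishes each cluster before leaving it, so it can be run a cluster at a time. The state is a pair $(S,W)$, consisting of the points found and the region examined. Initially $S=\mathcal C(x)$ and $W=B_r(S)$. In each *round*:

- We increase $\rho$ from $r$ until the swept set $D=B_\rho(S)\setminus W$ reaches a Poisson point $v$.
- We reveal $\mathcal C=\mathcal C_{W\cup D}(v)$ and move to the state $(S\cup\mathcal C,\,W\cup D\cup B_r(\mathcal C))$.

The sets $S$ at the starts of rounds are the sets $S_j$ with $\rho_j>r$. Before a round we may prescribe a *cap* on $\rho$. If the cap is reached, or no points remain, we put $\mathcal C=\varnothing$, add $D$ to $W$, and stop.

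Given the state $(S,W)$ and $v\notin W$, write $W(v)=W\cup B_{\operatorname{dist}(v,S)}(S)$.

**Lemma 4.2.** *Let $F$ be a bounded positive function on the non-negative integers, with $F(0)=1$. In round $i$, let $D_i$ be the swept set and $\mathcal C_i$ the new cluster. Put*

$$q_i(v)=1-\mathbb EF(|\mathcal C_{W(v)}(v)|),$$

*where the expectation is over a fresh Poisson process. Number the rounds from any stopping time. Then with probability at least $1-e^{-a}$, for all $k$,*

$$\sum_{i\le k}\Bigl(\log F(|\mathcal C_i|)+\lambda\int_{D_i}q_i(v)\,dv\Bigr)\le a.\tag{4.6}$$

**Proof.** Condition on the past. Let $D^*$ be the set that is swept if no point is found, and put $D(v)=W(v)\setminus W$ and $p=1-q_i$. The point found has density $\lambda e^{-\lambda|D(v)|}$ on $D^*$. So the exponential of the $i$th summand has conditional mean

$$\int_{D^*}\lambda p(v)\exp\Bigl(-\lambda\int_{D(v)}p\Bigr)dv+\exp\Bigl(-\lambda\int_{D^*}p\Bigr).$$

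This equals $1$, being the total probability of the outcomes of the same search in a Poisson process of intensity $\lambda p$. Thus the exponential of the sum in (4.6) is a non-negative martingale of mean one, and the maximal inequality applies. □

**Lemma 4.3.** *Suppose $1\le\Lambda\le t^{1/4}/a$ and $\varepsilon:=a^4\Lambda^3t^{-1/2}\le1$. With overwhelming probability, the following holds for every starting point in $\mathcal H$. If each $S_j$ with $t\le j<2t$ has a subset of at least $t/2$ points with potential at most $\Lambda$, then*

$$\rho_j\le r+\varepsilon\qquad\text{for all }t\le j<2t.$$

**Proof.** Impose the cap $r+\varepsilon$ in rounds that begin with $t\le|S|<2t$. Apply Lemma 4.2 from the first round, with $F(k)=e^{-hk}$.

Suppose that the hypothesis holds, the conclusion fails, and $\mathcal A$ occurs. Then a cap is reached, and the final state $(S,W)$ satisfies the conditions of Lemma 4.1. Every point $v\in W\setminus B_r(S)$ was swept in some round $i$. At that moment the examined region was contained in the final $W$, so $q_i(v)\ge q_W(v)$. Hence

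$$\lambda\sum_i\int_{D_i}q_i\ge\lambda\int_{W\setminus B_r(S)}q_W\ge ca^2.$$

On the other hand, $-\sum_i\log F(|\mathcal C_i|)\le2th\le C$. So (4.6) fails. □

**Lemma 4.4.** *Let $1\le t_0\le t$ be an integer, and let $m\ge1$ and $0<\varepsilon\le1$. With overwhelming probability, the following holds for every starting point in $\mathcal H$. If $\rho_j\le r+\varepsilon$ for $t_0\le j<2t$, then at most*

$$t_0+C(\varepsilon t\,m^{1/2}+ma)$$

*points of $S_{2t}$ belong to clusters with fewer than $m$ points.*

**Proof.** The small clusters meeting $S_{t_0}$ contain at most $t_0+m$ points. The other clusters meeting $S_{2t}$ are found in rounds that begin with $t_0\le|S|<2t$. Impose the cap $r+\varepsilon$ in these rounds. Each swept point then lies at a distance in $(r,r+\varepsilon]$ from one of at most $2t$ points. The swept sets are disjoint, so their total volume is $O(\varepsilon t)$.

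Apply Lemma 4.2 to these rounds, with $F(k)=\exp(\min(k,m)/m)$. By (2.2) and Lemma 3.2(i), $-q_i\lesssim m^{-1/2}$. Thus (4.6) gives

$$\sum_i\min(|\mathcal C_i|,m)\le ma+C\varepsilon t\,m^{1/2},$$

as required. □

**Proof of Theorem 2.3.** There are $O(\log n)$ admissible values of $t$. We may therefore use the preceding lemmas for all of them at once, and for all starting points.

*A crude bound.* By (3.8), Lemma 4.3 applies with $\Lambda=Cat^{3/d}$. Since $d\ge100$ and $a\le t^{1/100}$, we have $a^4\Lambda^3t^{-1/2}\lesssim t^{-0.34}$. So w.o.p., for all admissible $t$,

$$\rho_j\le1+t^{-1/3},\qquad t\le j<2t.\tag{4.7}$$

*The sharp bound.* Let $t\ge a^{200}$ be admissible and put $t_0=\lceil t^{3/4}\rceil$. Applying (4.7) at each scale from $t_0/2$ to $t$, we obtain $\rho_j\le r_t+3t^{-1/4}$ for $t_0\le j<2t$.

By Lemma 4.4 with $m=t^{1/8}$, only $O(t^{13/16})$ points of $S_{2t}$ lie outside $K_t$. So each $S_j$ with $t\le j<2t$ has at least $t/2$ points in $K_t$. By Lemma 3.4(ii), these points have potential $O(a)$. A second application of Lemma 4.3, now with $\Lambda=Ca$, shows that w.o.p.

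$$\rho_j\le1+a^8t^{-1/2},\qquad t\le j<2t.\tag{4.8}$$

*Lengths of paths.* For the same $t$, put $\varepsilon=a^8t^{-1/2}$ and $\delta=(d+1)\varepsilon$. Start from an added point $x$. Let $A$ be the event that $S_{2t}\setminus S_t$ contains a self-avoiding path with at least $a^9t^{1/2}$ vertices and with all edges of length at most $1+\varepsilon$.

Condition on the steps producing $S_t$. Let $\tilde P$ be the law of the next $t$ steps when the intensity in the unexamined region is lowered to $\mu=\lambda(1-\delta)$. We have $\mu(1+\varepsilon)^d\le\lambda(1-\varepsilon/2)$. By (2.1) and Lemma 3.2(i), the mean cluster size for intensity $\mu$ and radius $1+\varepsilon$ is $O(1/\varepsilon)$. Lemma 3.3 therefore gives

$$\tilde P[A]\le Cn\exp(-ca^{17}).$$

At each step, $\lambda$ times the newly examined volume is exponential, with rate $1$ under $P$ and rate $1-\delta$ under $\tilde P$. Given this volume, the position of the new point has the same law under both measures. The likelihood ratio of the two exponential laws has second moment $(1-\delta^2)^{-1}$ under $\tilde P$. Exhausting the torus merely censors an exponential variable, which cannot increase this moment. By the Cauchy–Schwarz inequality,

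$$P[A]^2\le(1-\delta^2)^{-t}\tilde P[A]\le Cn\exp(Ca^{16}-ca^{17}).$$

So w.o.p. $A$ fails for every starting point in $\mathcal H$.

The MST path from $x$ to a point of $S_{2t}$ visits its vertices in the order in which Prim's algorithm adds them. Split the path according to the dyadic scale of their arrival times. By (4.8) and the failure of $A$, its part in $S_{2t'}\setminus S_{t'}$ has fewer than $a^9(t')^{1/2}$ vertices, for each admissible $t'\in[a^{200},t]$. Summing, and writing $\operatorname{dist}_{\mathcal T}$ for graph distance in the MST, we obtain w.o.p.

$$\max_{y\in S_{2t}}\operatorname{dist}_{\mathcal T}(x,y)\lesssim a^{200}+a^9t^{1/2}.\tag{4.9}$$

After rescaling, (4.8) and (4.9) give the theorem for $j\ge2a^{200}$, provided $b$ is large enough. For smaller $j$, use the bound $\rho_j\lesssim a^{1/d}$ on $\mathcal A$ and the trivial bound $j$ on the graph distance. □

## 5. Proof of the laws for covering numbers and diameter

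Write $N(\ell)$ for the covering number of the MST on $\mathcal H$.

### 5.1. The upper bound

**Lemma 5.1.** *For admissible $t\ge a^{400}$, w.o.p.*

$$N(Ca^9t^{1/2})\lesssim a^{26}Vt^{-3/2}.$$

**Proof.** Put $m=ta^{-17}$, and call an $r_t$-cluster *large* if it has at least $m$ points. By (4.8), Lemma 4.4 applies with $t_0=t$ and $\varepsilon=2a^8t^{-1/2}$. It shows that at most $t+O(ta^{-1/2})<2t$ points of $S_{2t}$ lie outside large clusters. So $S_{2t}$ meets a large cluster, whatever the starting point. By (4.9), every vertex is within graph distance $Ca^9t^{1/2}$ of a large cluster.

By Lemma 3.3 and (3.4), w.o.p. every $r_t$-cluster has diameter at most $at^{1/2}$ in the MST. By Lemma 3.4(i), there are $O(a^{26}Vt^{-3/2})$ large clusters. Centre one ball in each. □

### 5.2. The lower bound

**Lemma 5.2.** *For admissible $t$, w.o.p.*

$$N(ct^{1/2})\ge cVt^{-3/2}.$$

**Proof.** Let $r=r_t$, so that $\chi\asymp t^{1/2}$. We perform $k=\lfloor c_2V/t\rfloor$ trials, starting with $W=\varnothing$. In each trial we choose an independent uniform $y\in\mathbb T$, reveal $\mathcal C_W(y)$, and add $B_r(\mathcal C_W(y))$ to $W$. The Poisson points revealed form complete $r$-clusters of $\mathcal H$, distinct from those of earlier trials.

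Put $R=\lfloor c_3t^{1/2}\rfloor$. Call a trial *successful* if $\mathcal C_W(y)$ has a point at distance more than $R$ from $y$ in its own graph.

A point of $\mathcal C(y)\setminus\mathcal C_W(y)$ is joined to $y$ through a Poisson point in $W$. By Mecke and BK, averaging over $y$, we have

$$\mathbb E|\mathcal C_W(y)|\ge\chi-C\chi^2|W|/V.$$

Now suppose each Poisson point is deleted independently with probability $1/R$. A point within graph distance $R$ of $y$ remains joined to $y$ with probability at least $1/4$. By (2.1) and Lemma 3.2(i), the expected number of points within that distance is therefore $O(R)$.

Choose $c_3$ and $c_4$ small. Whenever $|W|\le c_4Vt^{-1/2}$, the number of points of $\mathcal C_W(y)$ beyond distance $R$ then has mean at least $\chi/2$. Its second moment is at most $\chi^3$, by (3.3). So the conditional probability of success is at least $1/(4\chi)$.

By (3.3), the total size of the sets revealed in the $k$ trials exceeds $4\chi k$ with probability at most $\exp(-k/(4\chi))$. Here $k/\chi\asymp Vt^{-3/2}\ge a^3$. Thus, for $c_2$ small, the condition on $|W|$ holds throughout, w.o.p. By comparison with a binomial variable, w.o.p. there are at least $cVt^{-3/2}$ successes.

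Each success yields an $r$-cluster of $\mathcal H$ with two points at distance at least $R-1$ in its graph, and hence also in the MST. So the MST contains $cVt^{-3/2}$ vertex-disjoint paths, each with at least $4\ell$ edges, where $\ell=\lfloor(R-1)/4\rfloor$.

Root the MST. On each path, choose an endpoint at distance at least $2\ell$ from the vertex of the path nearest the root. If two chosen endpoints were within distance $2\ell$ of each other, their last common ancestor would lie on both paths, which is impossible. So no ball of radius $\ell$ contains two of them. □

### 5.3. Completion of the proofs

**Proof of Theorem 2.2.** Apply Lemmas 5.1 and 5.2 for all the permitted values of $t$, and condition on $|\mathcal H|=n$. Consecutive values of $t$ differ by a factor of $2$. The smallest and largest are within fixed powers of $a$ of $1$ and $n^{2/3}$, respectively. Since $N_n$ is non-increasing and $1\le N_n\le n$, the stated bounds follow for all $1\le\ell\le n^{1/3}$. None of the powers of $a$ depends on $d$, so $b$ can be taken to be absolute. □

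**Proof of Theorem 2.1.** A path in a tree meets a ball of radius $\ell$ in at most $2\ell+1$ vertices. Hence

$$\operatorname{diam}\mathcal T_n\le(2\ell+1)N_n(\ell).$$

Taking $\ell=n^{1/3}$ in Theorem 2.2 gives the upper bound, after enlarging $b$.

Conversely, $N_n(\ell)\ge2$ implies $\operatorname{diam}\mathcal T_n>\ell$. By Theorem 2.2, this holds w.o.p. for $\ell=n^{1/3}(\log n)^{-b}$.

The failure probabilities are summable in $n$, so (1.2) follows from the Borel–Cantelli lemma. □
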